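\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\B{\mathbb B}
\def\U{\mathbb U}
\def\ep{\epsilon}
\def\om{\omega}
\def\Om{\Omega}
\def\pa{\partial}
\def\na{\nabla}
\def\ga{\gamma}
\def\de{\delta}
\def\lam{\lambda}
\def\Lam{\Lambda}
\def\Si{\Sigma}
\def\vphi{\varphi}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cI{\mathcal I}
\def\cQ{\mathcal Q}
\def\cS{\mathcal S}
\DeclareMathOperator{\Sc}{Sc}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\capa}{cap}

\title{The isoperimetric quotient of scalar-flat conformal metrics and its extremal functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
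\maketitle

\begin{abstract}
Let $(M,g)$ be a compact $n$-manifold with boundary whose conformal Laplacian has positive first Dirichlet eigenvalue, and let $\Theta(M,g)$ be the supremum of the isoperimetric quotient over the scalar-flat metrics conformal to $g$. Hang, Wang and Yan conjectured that $\Theta(M,g)$ exceeds the Euclidean isoperimetric constant unless $M$ is conformal to a ball. We prove this conjecture for $3\le n\le7$, so that the supremum is always attained in these dimensions. We also prove it in every dimension under a local condition, which holds whenever the boundary has a nonumbilic point. The main step is a sharp inequality between mass and capacity, obtained by blow-up analysis at the boundary. In dimension three it gives the Riemannian inequality for zero area singularities conjectured by Bray, for any number of components.
\end{abstract}

\section{Introduction}

Let $(M,g)$ be a smooth compact connected Riemannian manifold of dimension $n\ge3$ with nonempty boundary. Let $L_g=-\Delta_g+c_n\Sc_g$, $c_n=\frac{n-2}{4(n-1)}$, be its conformal Laplacian. We always assume that the first Dirichlet eigenvalue $\lam_1(L_g)$ is positive. This condition is conformally invariant and holds for Euclidean domains. Under it, each smooth positive function on $\pa M$ extends to a positive solution of $L_gu=0$, and $u^{4/(n-2)}g$ is scalar-flat. Put
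\[
I(\ga)=\frac{|M|_\ga^{1/n}}{|\pa M|_\ga^{1/(n-1)}},\qquad
\Theta(M,g)=\sup\{I(\ga):\ \ga\in[g],\ \Sc_\ga=0\}.
\]
Thus $\Theta$ gives the best constant in
\[
\|u\|_{L^{2n/(n-2)}(M)}\le\Theta(M,g)^{\frac{n-2}2}\|u\|_{L^{2(n-1)/(n-2)}(\pa M)},\qquad L_gu=0,
\]
which is the analogue in higher dimensions of Carleman's inequality \cite{Ca}.

In \cite{HWY1}, Hang, Wang and Yan showed that $\Theta(\B)$ is the Euclidean isoperimetric constant, where $\B$ is the closed unit ball. In \cite{HWY2} they proved that $\Theta(\B)\le\Theta(M,g)<\infty$, and that $\Theta(M,g)$ is attained by a smooth metric if
\begin{equation}\label{strict}
\Theta(M,g)>\Theta(\B).
\end{equation}
They conjectured that \eqref{strict} holds unless $M$ is conformally diffeomorphic to $\B$.

Jin and Xiong \cite{JX} proved \eqref{strict} when $n\ge12$ and $\pa M$ has a nonumbilic point, and when $n\ge10$, $\pa M$ is umbilic and the Weyl tensor is nonzero somewhere on $\pa M$. Chen, Jin and Ruan \cite{CJR} lowered these dimensions to $9$ and $7$. Gluck and Zhu \cite{GZ} treated Euclidean annuli with a small hole. We know of no earlier proof of the full conjecture in any dimension.

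We say that $M$ is \emph{flat of order $k$} at $o\in\pa M$ if some metric in $[g]$ has the form $\de_{ij}+O(|x|^k)$ in some half-space chart centered at $o$. Put $k_0=\lfloor (n+1)/2\rfloor$. Our first result is the following.

\begin{theorem}\label{Main1}
Let $\lam_1(L_g)>0$. Then \eqref{strict} holds in each of the following cases:
\begin{itemize}
\item[(i)] $3\le n\le7$, and $M$ is not conformally diffeomorphic to $\B$;
\item[(ii)] $n\ge3$, and at some boundary point $M$ is not flat of order $k_0$.
\end{itemize}
\end{theorem}

A nonumbilic point is not flat of order $2$, and a point with nonzero Weyl tensor is not flat of order $3$. Hence (ii) contains the results of \cite{JX,CJR}. It also covers, in every dimension, all smooth bounded Euclidean domains with connected boundary other than balls. We do not settle the case in which $n\ge8$ and every boundary point is flat of order $k_0$.

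For extremal functions we obtain the following statement.

\begin{theorem}\label{Main2}
Let $\lam_1(L_g)>0$. If $3\le n\le7$, or if (ii) holds, there is a smooth $u>0$ with $L_gu=0$ and $I(u^{4/(n-2)}g)=\Theta(M,g)$.
\end{theorem}

Case (i) rests on an inequality for asymptotically flat manifolds. Throughout,
\[
\om=|S^{n-1}|,\qquad p=\frac{2(n-1)}{n-2},\qquad q=\frac p{p-1}=\frac{2(n-1)}n.
\]
By an asymptotically flat manifold we mean a complete connected manifold with integrable scalar curvature which, outside a compact set, is the exterior of a ball with $g_{ij}-\de_{ij}=O_2(|x|^{-\sigma})$, $\sigma>\frac{n-2}2$. Its mass is
\[
m=\frac1{2(n-1)\om}\lim_{r\to\infty}\int_{|x|=r}(\pa_jg_{ij}-\pa_ig_{jj})\frac{x_i}r.
\]

\begin{theorem}\label{Main3}
Let $(N,g)$ be asymptotically flat of dimension $3\le n\le7$, with $\Sc_g\ge0$ and smooth compact nonempty boundary $\Si$. Let $\vphi$ be the harmonic function which vanishes on $\Si$ and tends to $1$ at infinity, and let $\capa(\Si)=\frac1{(n-2)\om}\int_\Si|\na\vphi|$. Then
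\begin{equation}\label{masscap}
m\ \ge\ 2\capa(\Si)-\frac2{(n-2)^2}\Big(\frac1\om\int_\Si|\na\vphi|^q\Big)^{2/q}.
\end{equation}
\end{theorem}

Equality holds outside a Euclidean ball. No assumption is made on the mean curvature or on the number of components of $\Si$.

For $n=3$, the last term of \eqref{masscap}, with its sign, is the regular mass of Bray and Jauregui \cite{BJ}. The mass $m_{\rm ZAS}$ of a zero area singularity is the supremum of the upper limits of this term along sequences of surfaces converging to the singularity. Applying \eqref{masscap} outside each surface gives the Riemannian ZAS inequality $m\ge m_{\rm ZAS}$. Robbins \cite{Ro} proved it for a connected singularity. In \cite{BJ} the general case is derived from the Penrose inequality and an unproved ``conformal conjecture''. We use that derivation, and we prove an approximate form of the conjecture which suffices for it. The idea of maximizing the least enclosing area over harmonic conformal factors is due to Jauregui \cite{Ja}. What we add is a finite-dimensional class of boundary data, with many scales, in which the regularity problem for maximizers does not arise.

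Our plan resembles that of Nguyen's work \cite{Ng} on the Moser--Trudinger inequality for functions of mean value zero, where concentration also occurs at the boundary. One maximizes a subcritical functional, blows up at a boundary point, derives a capacity estimate, and, following \cite{Ng}, exceeds the concentration level by a test function built from a Green function. In \cite{Ng} the capacity estimate bounds the concentration level. Here that level is known, and the capacity estimate gives the sign of the contribution of the Green function. The division into a local and a global case follows the Yamabe problem; see in particular Brendle and Chen \cite{BrC}.

Section 2 sets up the subcritical problem, and Section 3 studies its maximizers near $\Si$. Theorem \ref{Main3} is proved in Section 4. The test functions are constructed in Section 5 and used in Section 6 to prove Theorems \ref{Main1} and \ref{Main2}.

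\section{Extremal functions for a subcritical problem}

In Sections 2--4, $(N,g)$, $\Si$ and $\vphi$ are as in Theorem \ref{Main3}, and $\nu$ is the unit normal of $\Si$ pointing into $N$. For $f\in C^\infty(\Si)$ let $Pf$ be the harmonic extension which vanishes at infinity. For $f>0$ put
\[
u_f=\vphi+Pf,\qquad g_f=u_f^{4/(n-2)}g,\qquad A(f)=\int_\Si f^p=|\Si|_{g_f}.
\]
The metric $g_f$ is asymptotically flat and has nonnegative scalar curvature. By Green's formula its mass is
\begin{equation}\label{massf}
m(g_f)=m-2\capa(\Si)+\frac2{(n-2)\om}\int_\Si f|\na\vphi|.
\end{equation}

Attach an open collar to $N$ along $\Si$ and extend $g$ smoothly. An \emph{enclosure} is a bounded set $E$ of finite perimeter which contains the collar. Define
\[
\alpha(f)=\inf_E\int_{\pa^*E}u_f^p\,d\mathcal H^{n-1}.
\]
We use standard facts on sets of finite perimeter, for which see \cite{Ma}. Large coordinate spheres are mean convex for $g_f$. Hence minimizing enclosures exist, and they lie in a fixed bounded set when $f$ is bounded. In particular $\alpha$ is continuous under uniform convergence of positive functions. The union of two minimizers is a minimizer, so there is a largest one, denoted $E_f$. Since $n\le7$, its boundary is a smooth $g_f$-minimal hypersurface away from $\Si$.

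For $|x|\ge r_0$ we have $u_f\le1+C\|f\|_1|x|^{2-n}$. Testing with the sphere of radius $r$, where $r^{n-2}=r_0^{n-2}+\|f\|_1$, gives
\begin{equation}\label{alpha}
\alpha(f)\le C(1+\|f\|_1)^{p/2}\le C(1+A(f)^{1/2}).
\end{equation}

For each $j\ge1$ fix a finite smooth partition of unity $\{\chi_{j\beta}\}_\beta$ on $\Si$. We require supports of diameter at most $2^{-j}$ with uniformly bounded overlap, and
\[
|\na^i\chi_{j\beta}|\le C2^{ij}\quad(i\le3),\qquad \int_\Si\chi_{j\beta}\ge c2^{-j(n-1)}.
\]
Given $0<\ep<\frac12$, $\Lam\ge1$ and an integer $J\ge1$, consider the functions
\begin{equation}\label{class}
f=\ep+\frac\Lam J\sum_{j=J+1}^{2J}f_j,\qquad f_j=\sum_\beta a_{j\beta}\chi_{j\beta},\qquad 0\le a_{j\beta}\le1.
\end{equation}
They satisfy $\ep\le u_f\le\Lam+1$. We maximize
\[
\Phi_\ep(f)=\alpha(f)-(1-\ep)A(f)
\]
over the coefficients $a_{j\beta}$.

\begin{proposition}\label{sub}
The maximum is attained. Every maximizer satisfies
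\begin{equation}\label{apriori}
\alpha(f)\ge(1-\ep)A(f)-\ep^p|\Si|,\qquad A(f)\le C,
\end{equation}
with $C$ independent of $\ep,\Lam,J$. If $a_{j\beta}<1$, there is a minimizing enclosure $E$ for $f$ such that
\begin{equation}\label{EL}
\int_{\pa^*E}u_f^{p-1}P\chi_{j\beta}\le(1-\ep)\int_\Si f^{p-1}\chi_{j\beta}.
\end{equation}
\end{proposition}

\begin{proof}
We are maximizing a continuous function on a cube. Comparison with the constant $\ep$ gives the first inequality in \eqref{apriori}. The second then follows from \eqref{alpha}.

Write $\chi=\chi_{j\beta}$. For small $t>0$ the function $f+t\chi$ is of the form \eqref{class}. Let $E_t$ be a minimizing enclosure for it. By convexity of $u\mapsto u^p$ and maximality of $f$,
\[
pt\int_{\pa^*E_t}u_f^{p-1}P\chi\le\alpha(f+t\chi)-\alpha(f)\le(1-\ep)\big(A(f+t\chi)-A(f)\big).
\]
Along a sequence $t\to0$, the sets $E_t$ converge in $L^1$ to a set $E$. Perimeters with continuous nonnegative weights are lower semicontinuous. Hence $E$ is minimizing for $f$ and satisfies \eqref{EL}.
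\end{proof}

\section{Asymptotic behavior of the extremal functions}

Call $x\in\Si$ a \emph{contact point} if $|B_r(x)\setminus E_f|>0$ for all $r>0$. The aim of this section is the following result.

\begin{proposition}\label{nocontact}
There is $\Lam$, depending only on $(N,g)$, with this property. For each $\ep\in(0,\frac12)$ and all large $J$, a maximizer of $\Phi_\ep$ has no contact point.
\end{proposition}

We use two standard linear estimates. Rescaled Schauder estimates give
\begin{equation}\label{grad}
|\na Pf_j|+|\na P\chi_{j\beta}|\le C2^j.
\end{equation}
For $y$ near $\Si$, the kernel of $P$ is bounded above and below by constant multiples of $d(y,\Si)\,d(y,\xi)^{-n}$. In particular,
\begin{equation}\label{hopf}
\pa_\nu Pw(x)\ge c\int_\Si\frac{w(\xi)}{d(x,\xi)^n}\,d\xi\qquad\text{if } w\ge0,\ w(x)=0.
\end{equation}

\begin{lemma}\label{contact}
At a contact point $x$ of a maximizer we have $-\pa_\nu u_f(x)\le C\Lam$, with $C$ depending only on $(N,g)$. If $\Lam$ is large, depending only on $(N,g)$, then $f(x)<\ep+\Lam$.
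\end{lemma}

\begin{proof}
Write $u=u_f$ and $d=d(\cdot,\Si)$. We claim that $\dv(u^p\na d)(x)\ge0$. Suppose not. Take $\psi\ge0$ on $\Si$, supported near $x$, with $\psi(x)>0$, and extend it constantly along normal geodesics. Let $W=\{0<d<s\psi\}$ and $Y=\na(d-s\psi)/|\na(d-s\psi)|$. For small $s>0$ we have $\dv(u^pY)<0$ on $W$. The divergence theorem gives
\[
\int_{\pa^*(E_f\cup W)}u^p-\int_{\pa^*E_f}u^p\le\int_{W\setminus E_f}\dv(u^pY)<0,
\]
which contradicts minimality. Thus $p\,\pa_\nu u+f\Delta d\ge0$ at $x$, and the first assertion follows.

Suppose that $f(x)=\ep+\Lam$. Then $w=f(x)-f\ge0$ and $u=\vphi+f(x)(1-\vphi)-Pw$. Hence $\pa_\nu Pw(x)\le C\Lam$. Use \eqref{hopf}, restricted to $d(x,\xi)>r$, and the bound $\|f\|_1\le C$ from \eqref{apriori}. For all small $r$ we get
\[
c\Lam r^{-1}-Cr^{-n}\le C\Lam.
\]
This is false if we choose first $r$ small and then $\Lam$ large.
\end{proof}

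Fix such a $\Lam$, and fix $\ep$. Suppose that along a sequence $J\to\infty$ there are maximizers $f$ with contact points $x$. We omit the index $J$ where possible and pass to subsequences freely. Constants may now depend on $\ep$ and $\Lam$.

By Lemma \ref{contact} there is a largest $j\in\{J+1,\dots,2J\}$ with $f_j(x)<1$. Choose $\beta$ with $\chi_{j\beta}(x)>0$ and $a_{j\beta}<1$, and let $E_J$ be the enclosure in \eqref{EL}. Put $r=2^{-j}$. Let $y=(y',y_n)$ be Fermi coordinates at $x$, dilated by $1/r$. In these coordinates $r^{-2}g$ converges smoothly to the Euclidean metric on compact sets, and $N$ corresponds to $\{y_n\ge0\}$. We may assume that $f(x)\to b\ge\ep$.

\begin{lemma}\label{weight}
In these coordinates $u=u_f$ has the following properties:
\begin{itemize}
\item[(a)] $u\le b+o(1)$ uniformly on bounded subsets of $\{y_n\ge0\}$;
\item[(b)] $u\to b$ locally uniformly in $\{y_n>0\}$;
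\item[(c)] for almost every $y'$, $u(y',\cdot)\to b$ uniformly on bounded subsets of $[0,\infty)$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $w=\frac\Lam J\sum_{i>j}(1-f_i)$. Then $w\ge0$, and $w(x)=0$ by the choice of $j$. The function $f+w$ is a constant plus $\frac\Lam J\sum_{i\le j}f_i$. Hence \eqref{grad} gives
\[
r|\na u_{f+w}|\le Cr+\frac{Cr}J\sum_{i\le j}2^i\le\frac CJ .
\]
So $u_{f+w}\to b$ uniformly on bounded sets. Since $u=u_{f+w}-Pw$, this proves (a).

The same bound, Lemma \ref{contact} and \eqref{hopf} give
\begin{equation}\label{smallw}
r\int_\Si\frac{w(\xi)}{d(x,\xi)^n}\,d\xi\le\frac CJ.
\end{equation}
For $y$ in a compact subset of $\{y_n>0\}$ the kernel of $P$ is at most $Cr\,d(x,\xi)^{-n}$. This proves (b).

By \eqref{smallw} we also have $w\to0$ in $L^1_{\rm loc}(\R^{n-1})$. Splitting the Poisson integral, we obtain for $|y|\le R$
\[
Pw(y)\le C\mathcal M(w1_{B_{2R}})(y')+C_R/J,
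\]
where $\mathcal M$ is the Hardy--Littlewood maximal operator. By the weak type $(1,1)$ inequality the right side tends to $0$ in measure. A diagonal subsequence gives (c).
\end{proof}

\begin{lemma}\label{limit}
The sets $E_J$ converge in $L^1_{\rm loc}$ to $\{y_n<0\}$. For $\kappa\in\{p-1,p\}$, every weak limit of the measures $u^\kappa|D1_{E_J}|$ is at least $b^\kappa$ times the area measure of $\{y_n=0\}$.
\end{lemma}

\begin{proof}
Let $v(s)=|B_s\setminus E_J|$. This is positive for all $s>0$, because $E_J\subset E_f$. Comparison with $E_J\cup B_s$ gives ${\rm Per}(E_J;B_s)\le Cv'(s)$ for almost every $s$ in any fixed bounded interval, once $J$ is large. Thus the perimeters are locally bounded. The isoperimetric inequality gives $v^{(n-1)/n}\le Cv'$, whence $v(s)\ge cs^n$. So $E_J\to E$ in $L^1_{\rm loc}$, where
\begin{equation}\label{density}
E\supset\{y_n<0\},\qquad |B_s\setminus E|\ge cs^n\quad\text{for all }s>0.
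\end{equation}

Let $\mu$ be a weak limit of $u^\kappa|D1_{E_J}|$. We claim that
\begin{equation}\label{lsc}
\mu\ge b^\kappa|D1_E|.
\end{equation}
In $\{y_n>0\}$ this follows from Lemma \ref{weight}(b). Next, for almost every $y'$ the slices $1_{E_J}(y',\cdot)$ converge in $L^1_{\rm loc}(\R)$. Lemma \ref{weight}(c), lower semicontinuity on each line and Fatou's lemma give $\mu\ge b^\kappa|D_n1_E|$. On the plane $\{y_n=0\}$ the measures $|D_n1_E|$ and $|D1_E|$ agree. This proves \eqref{lsc}.

Let $F\supset\{y_n<0\}$ differ from $E$ only in a compact subset of $B_s$. Choose $s$ so that the traces of $1_{E_J}$ on $\pa B_s$ converge in $L^1$ to that of $1_E$. Compare $E_J$ with $(F\cap B_s)\cup(E_J\setminus B_s)$. By \eqref{lsc} and Lemma \ref{weight}(a), we get ${\rm Per}(E;B_s)\le{\rm Per}(F;B_s)$.

Taking the union of an arbitrary compact perturbation of $E$ with $\{y_n<0\}$ does not increase its perimeter. Hence $E$ is locally perimeter minimizing in $\R^n$, with no constraint. Since $n\le7$, Simons' theorem \cite[Chapter 28]{Ma} shows that $E$ is a half-space. By \eqref{density} it is $\{y_n<0\}$.
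\end{proof}

\begin{proof}[Proof of Proposition \ref{nocontact}]
By \eqref{grad}, the rescaled functions $P\chi_{j\beta}$ converge locally uniformly on $\{y_n\ge0\}$ to a continuous function $\psi\ge0$. The rescaled $\chi_{j\beta}$ are supported in a fixed ball and have integrals bounded below. So $0<\int\psi(y',0)\,dy'<\infty$. We pass to the limit in \eqref{EL}, using Lemma \ref{limit} on the left and Lemma \ref{weight}(a) on the right. The result is
\[
b^{p-1}\int\psi(y',0)\,dy'\le(1-\ep)\,b^{p-1}\int\psi(y',0)\,dy',
\]
a contradiction.
\end{proof}

\section{Capacity estimates}

We use the Riemannian Penrose inequality of Bray \cite{Br} and Bray and Lee \cite{BL}. \emph{Suppose that an asymptotically flat manifold of dimension $3\le n\le7$ has nonnegative scalar curvature. Suppose that its boundary is a compact minimal hypersurface of area $A$, possibly disconnected, and that no enclosing hypersurface has smaller area. Then $m\ge\frac12(A/\om)^{2/p}$.}

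\begin{proof}[Proof of Theorem \ref{Main3}]
Let $f$ be a maximizer without contact points. Then $\pa E_f$ is a smooth compact $g_f$-minimal hypersurface in the interior of $N$. It has area $\alpha(f)$, and no enclosing hypersurface has smaller area. Its exterior is connected, since filling in a bounded component would decrease the area. Put
\[
a=(A(f)/\om)^{1/p},\qquad Z=\Big(\frac1\om\int_\Si|\na\vphi|^q\Big)^{1/q}.
\]
By \eqref{apriori} and the Penrose inequality, $m(g_f)\ge\frac12a^2-o(1)$ as $\ep\to0$. By \eqref{massf} and H\"older's inequality,
\[
m-2\capa(\Si)\ge\frac{a^2}2-\frac{2Za}{n-2}-o(1)\ge-\frac{2Z^2}{(n-2)^2}-o(1).
\]
Let $\ep\to0$.
\end{proof}

We shall need the special case in which $|\na\vphi|=\frac{n-2}2$ on $\Si$. With $A=|\Si|$, inequality \eqref{masscap} then reads $m\ge A/\om-\frac12(A/\om)^{n/(n-1)}$. For $A$ near $\om$ this gives
\begin{equation}\label{special}
2(n-1)\om\big(m-\tfrac12\big)-(n-2)(A-\om)\ge-C(A-\om)^2.
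\end{equation}

\section{Test functions}

We return to the compact manifold $(M,g)$, and $\ep$ now denotes a concentration scale. Put $\cI(\ga)=\log I(\ga)-\log\Theta(\B)$. We look for scalar-flat metrics $\ga\in[g]$ with $\cI(\ga)>0$.

\subsection{Concentration at a boundary point}

Fix $o\in\pa M$. Let $k\in\{1,\dots,k_0\}$ be the largest integer in this range for which $M$ is flat of order $k$ at $o$. After a conformal change and a dilation, we have in a chart containing $\{|x|\le1,\ x_n\ge0\}$
\[
g=\exp h,\qquad \tr h=0,\qquad h=H+O(|x|^{k+1}),
\]
where $H$ is a homogeneous polynomial of degree $k$.

Extend $r=|x|$ to a smooth positive function on $\hat M=M\setminus\{o\}$. Put $\hat g=r^{-4}g$, $\hat\rho=1/r$ and $y=x/|x|^2$. In the coordinates $y$, the end of $\hat M$ is $\{|y|\ge1,\ y_n\ge0\}$, and $\hat g=\de+O(|y|^{-k})$. For $R\ge1$ let
\[
\Om_R=\{|x|\le1/R\},\qquad K_R=\overline{M\setminus\Om_R}.
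\]

Let $\Psi$ be a M\"obius map of the upper half-space onto the ball with $\Psi(0)=z_0:=-e_n$ and $d\Psi(0)={\rm Id}$. The coordinates $z=\Psi(\ep y)$ identify $\Om_1$ with $\B$ minus a neighborhood of $z_0$ of size $\ep$. Extend $y$ smoothly over $K_1$ as a map into $\R^n$, and for small $\ep$ put
\[
g_\ep=\ep^2|\Psi'(\ep y)|^2\hat g,
\]
where $|\Psi'|$ is the conformal factor. This is a smooth metric in $[g]$, and $\ep^{-2}g_\ep\to\hat g$ smoothly on each $K_R$.

Let $\rho=|z-z_0|+\ep$ on $\B$, and hence on $\Om_1$. Let $\rho=\ep$ on the rest of $M$, and put $t=\ep/\rho$. We write $w=O_*(\phi)$ if $\rho^j|\na^jw|\le C_j\phi$ for all $j\ge0$, uniformly in $\ep$. On $\hat M$ the same notation refers to $\hat g$ and $\hat\rho$.

The variable $\xi=x/\ep$ is a M\"obius function of $z$ which does not depend on $\ep$, and $|\xi|\asymp|z-z_0|^{-1}$ near $z_0$. Let $H^*$ be the field of endomorphisms $H(\xi)$, written in the coordinates $z$. On $\Om_1$ we then have
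\begin{equation}\label{gep}
g_\ep=\exp h_\ep,\qquad h_\ep=\ep^kH^*+O_*(t^{k+1}),\qquad \ep^kH^*=O_*(t^k).
\end{equation}
We also use an auxiliary metric $g'_\ep$, which need not lie in $[g]$. It is obtained by multiplying $h_\ep$ by a fixed cut-off function equal to $0$ for $|z|\le\frac14$ and to $1$ for $|z|\ge\frac12$.

\begin{lemma}\label{linear}
Let $-1<s<n-1$.
\begin{itemize}
\item[(a)] If $F=O_*(\hat\rho^{-s-2})$ and $f=O_*(\hat\rho^{-s})$, the problem $L_{\hat g}w=F$, $w|_{\pa\hat M}=f$ has a unique solution $w=O_*(\hat\rho^{-s})$. The bounds are uniform under small smooth changes of $\hat g$ on a fixed compact set.
\item[(b)] Let $L$ be $L_{g_\ep}$ or $L_{g'_\ep}$ on $M$, or $-\Delta$ on $\B$. For small $\ep$ we have $\lam_1(L)>0$. If $Lw=O_*(\rho^{-2}t^s)$ and the boundary values of $w$ are $O_*(t^s)$, then $w=O_*(t^s)$.
\end{itemize}
\end{lemma}

\begin{proof}
By Schauder estimates it suffices to bound $|w|$. We have $s(s+2-n)<n-1$, and $n-1$ is the first Dirichlet eigenvalue of the hemisphere. So there is a function $W_s$, homogeneous of degree $-s$ and positive on the closed half-space minus the origin, with $-\Delta W_s=|x|^{-s-2}$.

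(a) Since $L_{\hat g}w=r^{n+2}L_g(r^{2-n}w)$, we may work with $L_g$ and the weight $r^{-s'}$, where $s'=n-2-s\in(-1,n-1)$. Let $\psi$ solve $L_g\psi=1$ with $\psi=r^2$ on $\pa M$. Then $\psi>0$ on $\hat M$ and $\psi=O(r)$. Cut off $W_{s'}$ outside a small neighborhood of $o$ and add a large multiple of $\psi$. The resulting function $W$ satisfies $W\asymp r^{-s'}$ and $L_gW\ge cr^{-s'-2}$. Exhaustion and the maximum principle give existence and the bound. The barrier for a slightly larger $s'$ gives uniqueness. The same barriers work for nearby metrics.

(b) On $\B$ the barrier $W_s(z-(1+\ep)z_0)$ suffices. On $M$, \eqref{gep} gives a fixed $R$ such that $LW_s(z-z_0)\ge c\rho^{-s-2}$ on $\Om_R$. Suppose that the estimate fails. Then there are $\ep\to0$ and $w_\ep$ with $\sup t^{-s}|w_\ep|=1$, whose data tend to zero in the weighted supremum norms. The maximum principle on $\Om_R$ gives $\sup_{K_R}|w_\ep|\ge c$. A subsequence converges to a nonzero solution of the homogeneous problem in (a), which is impossible.

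This argument applies uniformly to the metrics obtained by interpolating linearly between the cut-off function and $1$. So none of them has a Dirichlet kernel. Since $\lam_1(L_{g_\ep})>0$, it follows that $\lam_1(L_{g'_\ep})>0$.
\end{proof}

We shall use the following standard identity several times. Let $\Sc'_\beta$ be the linearization of scalar curvature at a metric $\beta$. For a function $V$ and a symmetric tensor $e$,
\begin{equation}\label{flux}
V\Sc'_\beta(e)=\langle\cS_\beta V,e\rangle+\dv\U_\beta(V,e),
\end{equation}
where
\begin{align*}
\cS_\beta V&=\na^2V-(\Delta V)\beta-V\Ric_\beta,\\
\U_\beta(V,e)&=V(\dv e-d\tr e)-e(\na V,\cdot)+(\tr e)\,dV.
\end{align*}
Suppose that $V$ is positive inside and vanishes on the boundary. Then the outward flux density of $\U_\beta$ there is $-|\na V|\tr_\pa e$. Here $\tr_\pa$ is the tangential trace, so $\frac12\tr_\pa e$ is the linearized area element. On $\B$ we put
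\[
\lam=\tfrac12(1-|z|^2),\qquad\text{so that}\qquad \cS_\de\lam=(n-1)\de.
\]

\subsection{The case $k<k_0$}

\begin{proposition}\label{local}
If $k<k_0$, then \eqref{strict} holds.
\end{proposition}

In this case $2k\le n-1$. Put $\theta_\ep=\ep^{2k}$ if $2k<n-1$, and $\theta_\ep=\ep^{n-1}\log(1/\ep)$ if $2k=n-1$.

By \eqref{flux}, the flat metric is a critical point, among all metrics on $\B$, of
\begin{equation}\label{lagr}
\ga\longmapsto\cI(\ga)-\frac1{2(n-1)\om}\int_\B\lam\Sc_\ga\,dz .
\end{equation}
This use of $\lam$ comes from Miao and Tam \cite{MT}. Let $\cQ(e)$ be the quadratic term in the Taylor expansion of \eqref{lagr} at $\ga=\de+e$.

Put $(\cD X)_{ij}=\pa_iX_j+\pa_jX_i-\frac2n(\dv X)\de_{ij}$. For $n\ge3$, $\|\cD X\|_{L^2}$ controls the $H^1$ norm of $X$ on a ball modulo conformal Killing fields \cite{Da}. By minimizing $\|\bar h-\cD X\|_{L^2}$ and using elliptic regularity, we can therefore write every smooth trace-free symmetric tensor $\bar h$ on $\B$ as
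\begin{equation}\label{york}
\bar h=T+\cD X,\qquad \tr T=0,\quad \dv T=0,\quad Tz=0\ \text{ on }\pa\B,
\end{equation}
with $T$ and $X$ smooth. Let $\eta=X\cdot z$ on $\pa\B$. A subscript $\ell$ denotes the spherical harmonic component of degree $\ell$, and $\|\cdot\|$ is the norm of $L^2(\pa\B)$.

\begin{lemma}\label{second}
Let $a$ be smooth and harmonic on $\B$, and let $e_{ij}=T_{ij}+\pa_iX_j+\pa_jX_i+2a\de_{ij}$. Then
\[
\om\cQ(e)=Q_0-\sum_{\ell\ge2}\mu_\ell\Big\|a_\ell+\frac{n+2\ell}n\eta_\ell\Big\|^2,\qquad \mu_\ell=\frac{n(\ell-1)}{2(n+2\ell)},
\]
where
\[
Q_0=\frac1{8(n-1)}\int_\B\lam|\na T|^2+\frac{n-2}{2n(n-1)}\sum_{\ell\ge2}\ell(\ell-1)\|\eta_\ell\|^2 .
\]
\end{lemma}

\begin{proof}
Since $\de$ is a critical point, we may use any path with tangent $e$. Extend $a$ and the trace-free tensor $T$ smoothly beyond $\B$. We take the pull-back of
\[
\big(1+\tfrac{n-2}2sa\big)^{4/(n-2)}\exp(sT)
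\]
under $z\mapsto z+sX$. Its scalar curvature is
\[
s^2\big(2(n-1)T_{ij}\pa_i\pa_ja-\tfrac14|\na T|^2\big)+O(s^3).
\]
The vector field $Y=Tz$ is divergence free and vanishes on $\pa\B$. Therefore $\int\lam T_{ij}\pa_i\pa_ja=\int Y\cdot\na a=0$. So the integral in \eqref{lagr} produces the first term of $Q_0$.

The volume element does not involve $T$. The area element involves it only through the factor $\langle\exp(-sT)\nu_s,\nu_s\rangle^{1/2}$, where $\nu_s$ is the Euclidean normal of the displaced sphere. On $\pa\B$ we have $Tz=0$ and $\pa_r(Y\cdot z)=\dv Y=0$. Hence this factor is $1+O(s^3)$, and we may take $T=0$ in computing $\cI$.

The displaced sphere is the radial graph of $1+s\eta+O(s^2)$. The $O(s^2)$ term does not affect $\cI$ to second order, since the ball is critical. By scale invariance we may also assume $a_0=\eta_0=0$. The coefficients of $s^2$ in the volume and in the area are then
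\begin{align*}
V_2&=\sum_\ell\int_{\pa\B}\Big(\frac{n-1}2\eta_\ell^2+na_\ell\eta_\ell+\frac{n(n+2)}{4(n+2\ell)}a_\ell^2\Big),\\
A_2&=\sum_\ell\int_{\pa\B}\Big(\frac{(n-1)(n-2)+\ell(\ell+n-2)}2\eta_\ell^2\\
&\hspace{3cm}+(n-1)(n-1+\ell)a_\ell\eta_\ell+\frac{n(n-1)}4a_\ell^2\Big).
\end{align*}
Thus the coefficient of $s^2$ in $\om\cI$ is
\[
V_2-\frac{A_2}{n-1}=-\sum_{\ell\ge2}\frac{\ell-1}2\int_{\pa\B}\Big(\frac{\ell+n-1}{n-1}\eta_\ell^2+2a_\ell\eta_\ell+\frac n{n+2\ell}a_\ell^2\Big).
\]
Completing the square in $a_\ell$ finishes the proof.
\end{proof}

\begin{lemma}\label{coercive}
There are smooth trace-free symmetric tensors $\bar h=O_*(t^k)$ on $\B$, equal to $\ep^kH^*$ on $\Om_2$, for which $Q_0\ge c\theta_\ep$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a cut-off function of $y$, equal to $0$ for $|y|\le1$ and to $1$ for $|y|\ge2$. The operator $\cD$, regarded as taking values in endomorphisms, commutes with M\"obius maps. Note that
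\begin{equation}\label{dyadic}
\sum_{0\le j\le\log_2(1/\ep)-2}\ep^{2k}2^{j(2k+1-n)}\ge c\theta_\ep.
\end{equation}
Below, $j$ runs over this range.

\emph{Case 1: $H$ is not of the form $\cD X$ with $X$ polynomial.} Take $\bar h=\ep^k\zeta H^*$. Fix a ball $U$ compactly contained in $\{1<|\xi|<2,\ \xi_n>0\}$. The range of $\cD:H^1(U)\to L^2(U)$ is closed. It does not contain $H$: the third derivatives of $X$ are linear combinations of the second derivatives of $\cD X$, so any solution would be a polynomial. Thus $H$ is at positive distance from this range.

The image $U_j\subset\B$ of $2^jU$ is a ball whose radius and distance from $\pa\B$ are comparable to $2^{-j}$. On $U_j$, the squared $L^2$ distance of $\bar h$ from the range of $\cD$ is at least $c\ep^{2k}2^{j(2k-n)}$. Constant trace-free tensors belong to this range. Hence Poincar\'e's inequality gives
\[
\int_{U_j}\lam|\na T|^2\ge c\ep^{2k}2^{j(2k+1-n)}.
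\]
The $U_j$ are disjoint, so \eqref{dyadic} applies.

\emph{Case 2: $H=\cD X$ with $X$ polynomial.} We may take $X$ homogeneous of degree $k+1$. The normal components of conformal Killing fields on $\{x_n=0\}$ form the space
\[
\mathcal N={\rm span}\{1,x_1,\dots,x_{n-1},|x'|^2\}.
\]
We claim that $X_n|_{x_n=0}\notin\mathcal N$. Otherwise, after subtracting a homogeneous conformal Killing field, $X$ is tangent to the boundary. The change of chart $x\mapsto x-X(x)$ then shows that $M$ is flat of order $k+1$ at $o$. This contradicts the choice of $k$.

Let $X^*$ be the vector field $X(\xi)$ in the coordinates $z$. Then $\zeta X^*=O_*(\rho^{1-k})$. Take $\bar h=\cD(\ep^k\zeta X^*)$, so that $T=0$ and $\eta=\ep^k\zeta X^*\cdot z$. The space $\mathcal N$ corresponds to the spherical harmonics of degree at most one.

Fix a ball $U'\subset\{1<|\xi|<2,\ \xi_n=0\}$, and let $U'_j\subset\pa\B$ be the image of $2^jU'$. On $U_j'$, the squared $L^2$ distance of $\eta$ from these harmonics is at least $c\ep^{2k}2^{j(2k-1-n)}$. By Poincar\'e's inequality,
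\[
\int_{U'_j}|\na(\eta-\eta_0-\eta_1)|^2\ge c\ep^{2k}2^{j(2k+1-n)}.
\]
We conclude again by \eqref{dyadic}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
Take $\bar h$ from Lemma \ref{coercive}. Solve $\Delta w_0=c_n\pa_i\pa_j\bar h_{ij}$ in $\B$ with $w_0=0$ on $\pa\B$, and put $e_0=\bar h+\frac4{n-2}w_0\de$. Then $\Sc'_\de(e_0)=0$, and $e_0=O_*(t^k)$ by Lemma \ref{linear}. By \eqref{york}, $e_0$ has the form in Lemma \ref{second}; the function $a$ is harmonic because $\Sc'_\de(e_0)=0$. Hence there is a function $\sigma$ on $\pa\B$, with $\sigma_0=\sigma_1=0$, such that for all smooth harmonic $b$
\begin{equation}\label{Qb}
\om\cQ(e_0+2b\de)=Q_0-\sum_{\ell\ge2}\mu_\ell\|b_\ell-\sigma_\ell/\mu_\ell\|^2.
\end{equation}

We first show that $\sigma=O_*(t^k)$. The part of \eqref{Qb} which is linear in $b$ is $2\int_{\pa\B}\sigma b$. By the definition of $\cQ$, this part is a sum of terms of three kinds: integrals of $\lam\,\pa^ie_0\,\pa^{2-i}b$ over $\B$, integrals of $e_0b$ over $\B$ or $\pa\B$, and products of an integral of $e_0$ with an integral of $b$. Integrating by parts and using $\lam|_{\pa\B}=0$, we write it as
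\[
\int_\B Fb+\int_{\pa\B}F_1b,\qquad F=O_*(\rho^{-1}t^k),\quad F_1=O_*(t^k).
\]
Solve $\Delta v=F$ with $v|_{\pa\B}=0$. Lemma \ref{linear} with $s=k-1$ gives $v=O_*(\rho t^k)$. Thus $2\sigma=\pa_rv+F_1=O_*(t^k)$. In particular $\|\sigma\|^2\le C\theta_\ep$ and $\|\sigma\|_{L^1}\le C\ep^k$.

We have $\mu_\ell=\frac n4+O(1/\ell)$. Let $b$ be harmonic with boundary values
\[
\frac4n\sigma+\sum_{2\le\ell\le\ell_0}\Big(\frac1{\mu_\ell}-\frac4n\Big)\sigma_\ell .
\]
The sum in \eqref{Qb} is then at most $C\ell_0^{-2}\theta_\ep$. Fix $\ell_0$ large, and put $w=w_0+\frac{n-2}2b$ and $\bar e=\bar h+\frac4{n-2}w\de$. We obtain
\[
w=O_*(t^k),\qquad \Delta w=c_n\pa_i\pa_j\bar h_{ij},\qquad \cQ(\bar e)\ge c\theta_\ep .
\]

Fix $R\ge2$ so that $|w|\le\frac12$ on $\Om_R$. Let $\zeta$ be a cut-off function of $y$ which vanishes on $K_R$ and equals $1$ on $\Om_{2R}$. Let $u>0$ solve $L_{g_\ep}u=0$ with $u=1+\zeta w$ on $\pa M$. By \eqref{gep}, $L_{g_\ep}(1+\zeta w)=O_*(\rho^{-2}t^{k+1})$. Since $k+\frac12<n-1$, Lemma \ref{linear} gives $u=1+\zeta w+O_*(t^{k+1/2})$. So $\ga=u^{4/(n-2)}g_\ep$ is scalar-flat, and
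\[
\ga-\de=\bar e+O_*(t^{k+1/2})\quad\text{on }\Om_{2R}.
\]

Fix $R'\ge2R$ with $|\ga-\de|\le\frac12$ on $\Om_{R'}$. We expand
\[
\cI(\ga)=\cI(\ga)-\frac1{2(n-1)\om}\int_{\Om_{R'}}\lam\Sc_\ga\,dz
\]
in powers of $\ga-\de$. The sets $K_{R'}$ and $\B\setminus\Om_{R'}$ contribute $O(\ep^{n-1})$. By \eqref{flux}, the linear terms cancel up to the flux through $\{|y|=R'\}$, which is also $O(\ep^{n-1})$. The cubic remainder, and the error made by replacing $\ga-\de$ with $\bar e$ in the quadratic terms, are bounded by
\[
C\int_\ep^1(\ep/\rho)^{2k+1/2}\rho^{n-2}\,d\rho=o(\theta_\ep).
\]
Since $\ep^{n-1}=o(\theta_\ep)$, we get $\cI(\ga)=\cQ(\bar e)+o(\theta_\ep)>0$ for small $\ep$.
\end{proof}

\subsection{The case $k=k_0$}

\begin{proposition}\label{global}
Let $k=k_0$ and $3\le n\le7$. Then \eqref{strict} holds unless $M$ is conformally diffeomorphic to $\B$.
\end{proposition}

Put $\tau=(2n-1)/4$. Then $n-1<2\tau<n$, $\tau<k$ and $\tau<n-1$. By Lemma \ref{linear}(a) there are unique solutions $\hat V$ and $\hat u$ of $L_{\hat g}w=0$ such that
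\begin{align*}
\hat V&=y_n+O_*(\hat\rho^{1-\tau}),& \hat V&=0\quad\text{on }\pa\hat M,\\
\hat u&=1+O_*(\hat\rho^{-\tau}),& \hat u&=|\na\hat V|^{(n-2)/n}\quad\text{on }\pa\hat M.
\end{align*}
We shall see in a moment that $\hat V>0$ in the interior, that $|\na\hat V|>0$ on the boundary, and that $\hat u>0$. Put
\[
\hat\ga=\hat u^{4/(n-2)}\hat g,\qquad V=\hat V/\hat u.
\]
Then $\hat\ga$ is scalar-flat, $V$ is $\hat\ga$-harmonic, and $|\na V|_{\hat\ga}=1$ on $\pa\hat M$. Define
\[
\cE_R=\int_{|y|=R,\ y_n>0}\U_\de(y_n,\hat\ga-\de)\cdot\frac y{|y|}\ -\ 2\big(|\pa M\cap K_R|_{\hat\ga}-|B_R^{n-1}|\big).
\]
Integrating \eqref{flux} between two hemispheres shows that $\cE=\lim_{R\to\infty}\cE_R$ exists, and that $\cE_R=\cE+O(R^{n-1-2\tau})$.

We now construct the test function. Let $G_0=\frac12(|z|^{2-n}-1)$. Let $G$ be the positive Dirichlet Green function of $L_{g'_\ep}$ with the same singularity at $z=0$. Let $\zeta$ be a cut-off function of $y$ which vanishes on $K_1$ and equals $1$ on $\Om_2$. Away from the pole, $L_{g'_\ep}(\zeta G_0)$ is $O_*(\rho^{-1}t^\tau)$ and vanishes for $|z|<\frac14$. Lemma \ref{linear} with $s=\tau-1$ gives
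\[
G=\zeta G_0+O_*(\rho t^\tau).
\]
By uniqueness, $\frac2{(n-2)\ep}G\to\hat V$ smoothly on each $K_R$. Thus $\hat V\ge0$, and the maximum principle and Hopf's lemma give the assertions about $\hat V$. It follows that
\[
f_\ep=\Big(\frac2{n-2}|\na G|\Big)^{(n-2)/n}=1+O_*(t^\tau)\quad\text{on }\pa M.
\]
Let $u_\ep$ and $u'_\ep$ be the extensions of $f_\ep$ in the kernels of $L_{g_\ep}$ and $L_{g'_\ep}$. By Lemma \ref{linear}, both are $1+O_*(t^\tau)$, and both converge to $\hat u$ on each $K_R$. In particular $\hat u\ge0$, so $\hat u>0$ by the maximum principle. Put
\[
\ga_\ep=u_\ep^{4/(n-2)}g_\ep,\qquad \ga'_\ep=(G+u'_\ep)^{4/(n-2)}g'_\ep .
\]
Both metrics are scalar-flat, and both give $\pa M$ the same area $A_\ep=\om+O(\ep^\tau)$. After multiplication by $\ep^{-2}$, both converge to $\hat\ga$ on each $K_R$. The first lies in $[g]$. The second is asymptotically flat on $M\setminus\{z=0\}$, and we denote its mass by $m_\ep$.

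\begin{lemma}\label{expansion}
As $\ep\to0$,
\begin{align}
2(n-1)\om\,\cI(\ga_\ep)&=\ep^{n-1}(\cE+o(1)),\label{exp1}\\
2(n-1)\om\big(m_\ep-\tfrac12\big)-(n-2)(A_\ep-\om)&=\tfrac{n-2}2\ep^{n-1}(\cE+o(1)).\label{exp2}
\end{align}
Consequently $\cE\ge0$.
\end{lemma}

\begin{proof}
Fix a large $R$ and integrate \eqref{flux} over $\Om_R$, with background $\de$, potential $\lam$ and $e=\ga_\ep-\de=O_*(t^\tau)$. The nonlinear terms of the scalar curvature and of the volume and area elements contribute at most
\[
C\int_{R\ep}^1(\ep/\rho)^{2\tau}\rho^{n-2}\,d\rho\le C\ep^{n-1}R^{n-1-2\tau}.
\]
On $\{|y|=R\}$ we have $\lam/\ep\to y_n$, and the rescaled metrics converge. The set $K_R$ has volume $O_R(\ep^n)$. Adding the area of $\pa M\cap K_R$, we obtain
\[
2(n-1)\Big(|M|_{\ga_\ep}-\frac\om n\Big)-2(A_\ep-\om)=\ep^{n-1}\big(\cE_R+o(1)+O(R^{n-1-2\tau})\big).
\]
Volume and area differ from those of $\B$ by $O(\ep^\tau)$. So the left side equals $2(n-1)\om\,\cI(\ga_\ep)+O(\ep^{2\tau})$. Letting $\ep\to0$ and then $R\to\infty$ gives \eqref{exp1}.

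For \eqref{exp2} we use the background $\beta=(G_0+1)^{4/(n-2)}\de$ on $\B\setminus\{0\}$. This is the Schwarzschild metric of mass $\frac12$, with horizon $\pa\B$ of area $\om$. The function $V_0=G_0/(G_0+1)$ satisfies $\cS_\beta V_0=0$. It tends to $1$ at the end $z=0$, and $|\na V_0|=\frac{n-2}2$ on $\pa\B$. Integrate \eqref{flux} over $\Om_R$ with $e=\ga'_\ep-\beta$.

At distance $d\gg1$ along the end, $e=O(\ep^\tau d^{2-n})$, with the corresponding bounds on derivatives. So the nonlinear terms there contribute $O(\ep^{2\tau})$, and the flux at infinity is $2(n-1)\om(m_\ep-\frac12)$. The other terms are as before, multiplied by $\frac{n-2}2$, except that there is no volume term. This proves \eqref{exp2}.

The function $\vphi$ of Theorem \ref{Main3} for $\ga'_\ep$ is $G/(G+u'_\ep)$. On $\pa M$ its gradient has length $f_\ep^{-n/(n-2)}|\na G|=\frac{n-2}2$. By \eqref{special}, the left side of \eqref{exp2} is at least $-C\ep^{2\tau}$. Hence $\cE\ge0$.
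\end{proof}

To treat equality we use the positive mass theorem of Almaraz, Barbosa and de Lima \cite{ABL} in the following form. \emph{Let $3\le n\le7$. Consider a complete scalar-flat manifold with minimal boundary which, outside a compact set, is the exterior of a half-ball with metric $\de+e$, where $e=O_2(|y|^{-\sigma})$ and $\sigma>\frac{n-2}2$. Suppose that}
\begin{equation}\label{halfmass}
\lim_{R\to\infty}\Big(\int_{|y|=R,\,y_n>0}(\pa_je_{ij}-\pa_ie_{jj})\frac{y_i}R+\int_{|y|=R,\,y_n=0}\sum_{a<n}e_{an}\frac{y_a}R\Big)=0.
\end{equation}
\emph{Then the manifold is isometric to a Euclidean half-space.}

\begin{lemma}\label{rigid}
If $\cE=0$, then $M$ is conformally diffeomorphic to $\B$.
\end{lemma}

\begin{proof}
We first show that $\cS_{\hat\ga}V=0$, by a deformation argument like the one for minimizers of the mass in \cite{Co}. Let $\sigma$ be a smooth symmetric tensor with compact support in the interior of $M$. For small $s$, the metric $\hat g+s\hat u^{-4/(n-2)}\sigma$ defines a smooth conformal class on $M$. This class has $\lam_1>0$ and is unchanged near $o$. Lemma \ref{expansion} applies to it, with the same coordinates on a smaller neighborhood of $o$. Denote by $\hat\ga_s$ and $\cE(s)\ge0$ the corresponding metric and limit.

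By Lemma \ref{linear}(a), $e_s=\hat\ga_s-\hat\ga=O_*(|s|\hat\rho^{-\tau})$. Moreover, $e_s$ is the sum of $s\sigma$, a pointwise multiple of $\hat\ga$, and a compactly supported term which is $O(s^2)$. The tensor $\cS_{\hat\ga}V$ is trace-free, since $\Delta V=0$ and $\Sc_{\hat\ga}=0$.

Integrate \eqref{flux} over $K_R$, with background $\hat\ga$, potential $V$ and tensor $e_s$. On $\{|y|=R\}$ we may replace $\U_{\hat\ga}(V,e_s)$ by $\U_\de(y_n,e_s)$, with a total error $O(R^{n-1-2\tau})$. Since $|\na V|=1$ on the boundary, letting $R\to\infty$ gives
\[
\cE(s)-\cE(0)=-s\int\langle\cS_{\hat\ga}V,\sigma\rangle+O(s^2).
\]
The left side is nonnegative for both signs of $s$. Hence $\cS_{\hat\ga}V=0$.

On the boundary this gives $\na^2V=0$, so $\pa\hat M$ is totally geodesic. We next verify \eqref{halfmass}. This is a half-space version of the fact that a boost symmetry forces the mass to vanish \cite{BC}. Write $\hat\ga=\de+e$ and $V=y_n+v$, and set
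\begin{align*}
Z_i&=\pa_je_{ij}-\pa_ie_{jj},\\
A_{ij}&=\pa_ie_{jn}-\pa_je_{in}+\de_{jn}Z_i-\de_{in}Z_j,\\
B_{ij}&=2(\de_{jn}\pa_iv-\de_{in}\pa_jv)+\de_{in}e_{jn}-\de_{jn}e_{in}-y_nA_{ij}.
\end{align*}
Twice the $(i,n)$ component of the linearized Einstein tensor is $\pa_jA_{ij}$. The Einstein tensor of $\hat\ga$ equals its Ricci tensor. The linear part of $2(\na^2V-(\Delta V)\hat\ga)_{in}$ is
\[
2(\pa_i\pa_nv-\de_{in}\Delta v)-\pa_ie_{nn}+\de_{in}(2\pa_je_{jn}-\pa_ne_{jj}).
\]
Combining these facts, we get
\[
0=2(\cS_{\hat\ga}V)_{in}=Z_i+\pa_jB_{ij}+O(|y|^{-2\tau-1}).
\]
Since $B$ is antisymmetric, the flux of $\pa_jB_{ij}$ through the hemisphere of radius $R$ is the integral of $\sum_{a<n}B_{na}y_a/R$ over its equator. On $\{y_n=0\}$ we have $v=0$, and hence $B_{na}=e_{an}$. This proves \eqref{halfmass}.

Thus $\hat M$ is conformally diffeomorphic to $\B$ minus a boundary point. By continuity, $M$ is locally conformally flat with umbilic boundary also at $o$. So a neighborhood of $o$ is conformal to a half-ball. In such a chart our diffeomorphism is a M\"obius map, by Liouville's theorem, and it therefore extends across $o$.
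\end{proof}

\begin{proof}[Proof of Proposition \ref{global}]
If $M$ is not conformally diffeomorphic to $\B$, Lemmas \ref{expansion} and \ref{rigid} give $\cE>0$. By \eqref{exp1}, $\cI(\ga_\ep)>0$ for small $\ep$.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{Main1}]
In case (ii), apply Proposition \ref{local} at a point where $M$ is not flat of order $k_0$. In case (i), choose any $o\in\pa M$. Apply Proposition \ref{local} if $k<k_0$, and Proposition \ref{global} if $k=k_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}]
If $M$ is conformally diffeomorphic to $\B$, the flat metric is extremal by \cite{HWY1}. Otherwise \eqref{strict} holds by Theorem \ref{Main1}, and the existence theorem of \cite{HWY2} stated in the introduction provides a smooth positive extremal function.
\end{proof}

\end{document}
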